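# An integral formula for invariant distributions, and the Jacquet–Rallis transfer over the real numbers

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $E/F$ be a quadratic extension of local fields of characteristic zero, with quadratic character $\eta$, and let $n\geq1$. Write $e$ for the last basis vector of $E^{n+1}$ and $e^*$ for the last coordinate. We regard $GL_n$ as the stabilizer of $e$ and $e^*$ in $GL_{n+1}$. The group $H_0=GL_n(F)$ acts by conjugation on
$$S=\{\gamma\in GL_{n+1}(E);\ \gamma\bar\gamma=1\}.$$
Let $\mathcal V$ be a set of representatives of the classes of nondegenerate Hermitian forms on $E^n$. Extend each $V\in\mathcal V$ to $E^{n+1}$ by making $e$ a unit vector orthogonal to $E^n$. This gives two unitary groups $H_V\subset G_V$.

A matrix $x$ of size $n+1$ is called regular semisimple if $\det(e^*x^{i+j}e)_{0\le i,j\le n}\neq0$. Fix a unitary character $\tilde\eta$ of $E^\times$ extending $\eta$. For regular semisimple $\gamma\in S$, put
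$$\omega_S(\gamma)=\tilde\eta\big(\det(\gamma)^{-\lfloor (n+1)/2\rfloor}\det(e^*,e^*\gamma,\dots,e^*\gamma^n)\big).$$
A function $f$ on $S$ and a family $(f_V)$ of functions on the groups $G_V$ are said to match if
$$\omega_S(\gamma)\int_{H_0}f(h^{-1}\gamma h)\,\eta(\det h)\,dh=\int_{H_V}f_V(h^{-1}gh)\,dh$$
whenever $\gamma\in S$ and $g\in G_V$ are regular semisimple and conjugate under $GL_n(E)$. These orbital integrals are the local terms of the trace formulas that Jacquet and Rallis introduced in [JR] for the unitary Gross–Prasad conjecture.

**Conjecture (Jacquet–Rallis transfer).** *Every $f\in C_c^\infty(S)$ matches a family $(f_V)\in\prod_V C_c^\infty(G_V)$, and conversely.*

Zhang proved this for non-archimedean $F$ ([Z2]). For $F=\mathbb R$, Xue proved that the functions admitting a match are dense in the Schwartz spaces ([X]). This is enough for many global applications. Matches for certain special functions are constructed in [BLZZ] and [MSY]. As far as I know, the conjecture itself has remained open over $\mathbb R$, both for compactly supported functions and for Schwartz functions.

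A second conjecture concerns the same integrals. In this article, distributions over $\mathbb R$ are always tempered.

**Conjecture (density principle).** *If all regular semisimple orbital integrals of a Schwartz function on $S$ vanish, then every $(H_0,\eta\circ\det)$-equivariant distribution vanishes on it. The same holds for functions on $G_V$ and $H_V$-invariant distributions.*

For non-archimedean $F$, this is studied in [Z1] and [RSZ], where cases with $n\le2$ are treated. It is used in [RSZ] to compare formulations of the arithmetic transfer conjecture. For general $n$, Chaudouard and Zydor obtained it for the singular distributions that occur in the global trace formula ([CZ]).

**Theorem.** *(i) The transfer conjecture holds for $F=\mathbb R$ and every $n$. It also holds with Schwartz functions in place of compactly supported functions.*

*(ii) The density principle holds for every $F$ and every $n$.*

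*The analogous statements hold for the Lie algebras.*

Both parts come from a formula that recovers an arbitrary equivariant distribution from generic orbital integrals. Let a reductive group $H$ act linearly on a space $X$, and let $\chi$ be a unitary character of $H$. We assume an inequality on weights, stated as condition (H) in 1.1. It holds when $X$ is the sum of the adjoint representation and a faithful self-dual representation. It therefore covers the Lie algebra versions of the actions above, and that of the orthogonal Gross–Prasad pair $SO_n\subset SO_{n+1}$. Under (H), the Hermitian form
$$B(f,g)=\int_H\chi(h)^{-1}\langle hf,g\rangle_{L^2(X)}\,dh$$
is defined on Schwartz functions. In the Jacquet–Rallis case, $B(f,f)$ is the squared $L^2$ norm of the orbital integrals of $f$.

A function $\Phi\in C_c^\infty(X\oplus X^*)$ defines an operator $Op(\Phi)$, which truncates both a function and its Fourier transform. For a $\chi$-equivariant distribution $\ell$, set
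$$I(\Phi;\ell,f)=\int_H\ell\big(h\,Op(\Phi)\,h^{-1}f\big)\,dh .$$
This expression has the form $B(f,g)$, so it depends only on the generic orbital integrals of $f$.

**Theorem.** *(i) There is an explicit sequence $(\Phi_N)$, independent of $\chi$, $\ell$ and $f$, such that*
$$\ell(f)=\lim_{N\to\infty}I(\Phi_N;\ell,f).$$

*(ii) Let $F=\mathbb R$. There is an $H$-invariant differential operator $D$ with polynomial coefficients such that the seminorms $B(D^kf,D^kf)^{1/2}$, $k\geq0$, define the topology of the separated $\chi$-coinvariants of the Schwartz space.*

Here is how the first theorem follows. Part (i) gives the density principle for Lie algebras directly. For the transfer, approximate $f$ by functions $f_j$ that admit matches $f_j'$, using Xue's theorem. The two sides are real forms of one complex representation, so they have the same invariant differential operators, and these operators preserve matching. By (ii), the $f_j'$ form a Cauchy sequence in the coinvariants. Its limit matches $f$. The Cayley transform then carries everything to the groups.

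The proof of the second theorem has features in common with Waldspurger's proof of his multiplicity formula in [W]. He writes an abstract quantity attached to invariant linear forms as a limit of truncated integrals of a kernel. He computes the limit by a Fourier transform and a change of truncation function, and he controls the part carried by the nilpotent cone by dilations ([W], sections 9 to 11). The method has since given many multiplicity formulas, cf. [BP], [Wa], [BW]. Here the space of invariant forms has infinite dimension, and our formula expresses its identity operator instead of its dimension.

The truncation we use is an Euler characteristic density. For non-archimedean $F$, it is modelled on Kottwitz's Euler–Poincaré function ([K]) and on the alternating sums of idempotents in [MS] and [BKV]. For $F=\mathbb R$, it is the pull-back of the Mathai–Quillen Thom form ([MQ]) by the gradient of the Kempf–Ness function ([KN]). Near the nilpotent cone, a dilation changes this density by an exact form. That is the source of (ii).

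Section 1 contains the definitions and the precise statement of the second theorem. Section 2 proves it for non-archimedean fields. Sections 3 and 4 prove it over $\mathbb R$. Section 5 deduces the first theorem.

## 1. Notation and statement of the formula

### 1.1 Groups and function spaces

In sections 1 to 4, $F$ is $\mathbb R$ or a finite extension of $\mathbb Q_p$. Let $X$ be an $F$-vector space of dimension $m\ge1$. Let $H$ be the group of $F$-points of a connected reductive subgroup of $SL(X)$, with Lie algebra $\mathfrak h$, and let $\chi$ be a unitary character of $H$. Fix Haar measures on $X$ and $H$. The group acts on $W=X\oplus X^*$. It acts on functions on $X$ or $W$ by $(hf)(x)=f(h^{-1}x)$. We write $a\ll b$ for an inequality $|a|\le Cb$ with a constant $C$.

Let $A$ be a maximal split torus of $H$, and put $\mathfrak a=X_*(A)\otimes\mathbb R$. For a representation $X'$ of $H$ and $Y\in\mathfrak a$, put
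$$\rho_{X'}(Y)=\sum_\mu\max(\mu(Y),0),$$
where $\mu$ runs over the weights of $A$ in $X'$, with multiplicities. These are the functions used in [BK]. We assume throughout

**(H)** $\quad\rho_X(Y)>\rho_{\mathfrak h}(Y)$ for every nonzero $Y\in\mathfrak a$.

Let $\mathcal S(X)$ be the Schwartz–Bruhat space, and put $\langle f,g\rangle=\int_Xf\bar g$. Let $\mathcal I(X)$ be the space of linear forms $\ell$ on $\mathcal S(X)$, continuous if $F=\mathbb R$, such that $\ell(hf)=\chi(h)\ell(f)$. Let $\overline{\mathcal S}(X)$ be the quotient of $\mathcal S(X)$ by the common kernel of these forms.

Suppose $F=\mathbb R$. Choose a Euclidean structure on $X$ for which $H$ is stable under transposition. Put $K=H\cap O(X)$, and let $\mathfrak p$ be the space of symmetric elements of $\mathfrak h$. Then $H=\exp(\mathfrak p)K$, and we may assume $\mathfrak a\subset\mathfrak p$. On $W$, the group $K$ acts by isometries and $\mathfrak p$ acts by symmetric operators. For $s\in\mathbb N$, put
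$$\|f\|_s=\sum_{|\alpha|+|\beta|\le s}\|x^\alpha\partial^\beta f\|_{L^2},\qquad \|\ell\|_{-s}=\sup_{\|f\|_s\le1}|\ell(f)|.$$
Each $\ell\in\mathcal I(X)$ has $\|\ell\|_{-s}<\infty$ for some $s$. The space $\overline{\mathcal S}(X)$ is a Fréchet space. By the Hahn–Banach theorem, its quotient seminorms are
$$(1)\qquad f\mapsto\sup\{|\ell(f)|;\ \ell\in\mathcal I(X),\ \|\ell\|_{-s}\le1\}.$$

### 1.2 The form $B$

For $F=\mathbb R$, define $\Xi(ke^Yk')=e^{-\rho_X(Y)}$ for $k,k'\in K$ and $Y\in\mathfrak a$. The weights of $X$ have sum zero, so $\Xi(h^{-1})=\Xi(h)\le1$.

**Lemma.** *(i) For $f,g\in\mathcal S(X)$, the function $h\mapsto\langle|hf|,|g|\rangle$ is integrable on $H$.*

*(ii) Let $F=\mathbb R$. There are $s_0\in\mathbb N$ and $0<\epsilon<1$ such that $\Xi^{1-\epsilon}$ is integrable and*
$$\langle|hf|,|g|\rangle\ll\Xi(h)\|f\|_{s_0}\|g\|_{s_0}.$$

Proof. Let $F=\mathbb R$. For $s_0$ large, $f(x)\ll\|f\|_{s_0}\prod_i(1+x_i^2)^{-1}$ in every orthonormal system of coordinates. We also have
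$$\int_{\mathbb R}(1+t^2)^{-1}(1+e^{-2\mu}t^2)^{-1}dt\ll\min(1,e^{\mu}).$$
Diagonalizing $Y$ gives the inequality of (ii). In the decomposition $H=K\exp(\mathfrak a)K$, the density of the Haar measure is $\ll e^{\rho_{\mathfrak h}(Y)}$. By (H) and homogeneity, $(1-\epsilon)\rho_X(Y)-\rho_{\mathfrak h}(Y)\geq c|Y|$ for small $\epsilon,c>0$. This proves (ii), and hence (i).

Let $F$ be non-archimedean, with uniformizer $\varpi$ and residue field of order $q$. For a suitable compact open set $C$, the sets $CY(\varpi)C$, $Y\in X_*(A)$, cover $H$. Such a set has volume $\ll q^{\rho_{\mathfrak h}(Y)}$. On it, our function is $\ll \mathrm{vol}(Y(\varpi)L\cap L)\ll q^{-\rho_X(Y)}$, where $L$ is a large fixed lattice. The sum over $Y$ converges by (H). $\square$

By the lemma, the integral
$$f^H(x)=\int_H\chi(h)^{-1}f(h^{-1}x)\,dh$$
converges absolutely for almost every $x$. We define
$$(1)\qquad B(f,g)=\int_H\chi(h)^{-1}\langle hf,g\rangle\,dh=\int_Xf^H\,\bar g .$$

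Suppose $F=\mathbb R$. Divide a Gaussian by its integral over $H$. This gives a function $c\geq0$ with $\int_Hc(hx)\,dh=1$ almost everywhere. Inserting this identity in (1) gives $B(f,g)=\int_Xc\,f^H\overline{g^H}$. So $B$ is positive semidefinite. Put $\|f\|_B=B(f,f)^{1/2}$. By the lemma and the Cauchy–Schwarz inequality,
$$(2)\qquad \|g\|_B\ll\|g\|_{s_0},\qquad B(f,g)\ll\|f\|_B\,\|g\|_{s_0}.$$

### 1.3 Truncated integrals

Fix an additive character $\psi$ of $F$. We take $\psi(t)=e^{it}$ if $F=\mathbb R$. Otherwise we take its conductor to be the ring of integers. Put $\hat f(\xi)=\int_Xf(x)\psi(-\xi(x))\,dx$, and give $X^*$ the dual measure. For $b\in C_c^\infty(W)$, define
$$Op(b)f(x)=\int_{X^*}b(x,\xi)\hat f(\xi)\psi(\xi(x))\,d\xi .$$
A change of variables gives $h\,Op(b)\,h^{-1}=Op(hb)$.

The kernel of $Op(b)$ belongs to $\mathcal S(X\times X)$. For $\ell\in\mathcal I(X)$, there is therefore a unique $g(\ell,b)\in\mathcal S(X)$ such that $\ell(Op(b)f)=\langle f,g(\ell,b)\rangle$ for all $f$. Then
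$$(1)\qquad \ell(Op(hb)f)=\chi(h)\,\ell(Op(b)h^{-1}f)=\chi(h)\,\langle h^{-1}f,g(\ell,b)\rangle .$$
By Lemma 1.2, the following integral converges absolutely:
$$(2)\qquad I(b;\ell,f)=\int_H\ell(Op(hb)f)\,dh=B(f,g(\ell,b)).$$

### 1.4 The theorem

**Theorem.** *(i) There is a sequence $(\Phi_N)$ in $C_c^\infty(W)$, independent of $\chi$, such that*
$$\ell(f)=\lim_{N\to\infty}I(\Phi_N;\ell,f)$$
*for all $\ell\in\mathcal I(X)$ and $f\in\mathcal S(X)$.*

*(ii) Let $F=\mathbb R$. There is a differential operator $D$ on $X$, with polynomial coefficients and commuting with $H$, that has the following property. For every $s$, there are $k\in\mathbb N$ and $C>0$ such that*
$$|\ell(f)|\le C\,\|\ell\|_{-s}\,\big(\|f\|_B+\|D^kf\|_B\big)$$
*for all $f\in\mathcal S(X)$ and all $\ell\in\mathcal I(X)$ with $\|\ell\|_{-s}<\infty$.*

Part (i) is proved in 2.3 and 4.5, and part (ii) in 4.6. Together with 1.2(1) and 1.3(2), part (i) has the following consequence.

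**Corollary.** *If $f^H=0$ almost everywhere, then $\ell(f)=0$ for every $\ell\in\mathcal I(X)$.*

## 2. The non-archimedean case

### 2.1 Lattices attached to points of the building

In this section $F$ is non-archimedean. Let $Z$ be the extended Bruhat–Tits building of $H$. It is a proper CAT(0) space on which $H$ acts properly and cocompactly. Cutting its vector factor into cubes gives an $H$-invariant, locally finite decomposition of $Z$ into bounded convex cells.

By Landvogt's theorem ([L]), there is an $H$-equivariant map from $Z$ to the extended building of $GL(X)$ that sends each apartment affinely into an apartment. The latter building is the space of ultrametric norms on $X$ ([GI]). So each $z\in Z$ defines a norm $|\cdot|_z$ on $X$, with the following properties.

(1) We have $|hx|_{hz}=|x|_z$.

(2) For each apartment there are a basis $(x_i)$ of $X$ and affine functions $\mu_i$ such that $|\sum t_ix_i|_z=\max_i|t_i|q^{\mu_i(z)}$ on that apartment.

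Give $X^*$ the dual norms, and give $W$ the maximum of the two norms. Properties (1) and (2) still hold. Fix $N\geq2$, and put
$$\Lambda_z=\{w\in W;\ |w|_z\le q^N\}=L_z\times L'_z,\qquad C(w)=\{z\in Z;\ w\in\Lambda_z\}.$$
By (2), the function $z\mapsto|w|_z$ is continuous, and $C(w)$ is closed and convex. A calculation in the basis of (2) shows that an element of $X$ annihilating $\varpi L'_z$ under $\psi$ has norm at most $q^{2-N}$. Hence

(3) the annihilator of $\varpi L'_z$ is contained in $\varpi L_z$.

### 2.2 An exact truncation

Fix $o\in Z$. Let $Z_R$ be the closed ball with centre $o$ and radius $R$. Put $\Lambda(R)=\bigcup_{z\in Z_R}\Lambda_z$. This is a finite union of lattices.

**Lemma.** *Suppose that $f$ is supported in $L_o$ and $\hat f$ is supported in $L'_o$. Then $Op(\mathbf 1_{\Lambda(R)})f=f$ for every $R\geq0$.*

Proof. For $y\in Z_R$, let $W_y$ be the set of $w$ such that $y$ is the point of $C(w)$ nearest to $o$. The sets $W_y$ partition $\Lambda(R)$. We have $W_o=\Lambda_o$ and $Op(\mathbf 1_{\Lambda_o})f=f$.

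Let $w\in W_y$ and $w'\in w+\varpi\Lambda_y$. For $z$ near $y$ we have $|w-w'|_z<q^N$. So $C(w)$ and $C(w')$ coincide near $y$. On a convex set, a local minimum of the distance to $o$ is a global minimum. Hence $w'\in W_y$. Each $W_y$ is thus a union of cosets of $\varpi\Lambda_y$. Since $\Lambda(R)$ is compact, there are finitely many such cosets in all.

Let $M\times M'$ be one of these cosets, with $y\neq o$. The operator $Op(\mathbf 1_{M\times M'})$ is the product of two projections. One multiplies a function by $\mathbf 1_M$, and the other multiplies its Fourier transform by $\mathbf 1_{M'}$. They commute by 2.1(3). The coset does not meet $\Lambda_o$, so $M\cap L_o=\emptyset$ or $M'\cap L'_o=\emptyset$. One of the two projections therefore kills $f$, and so does their product. $\square$

### 2.3 Proof of Theorem 1.4(i) for non-archimedean $F$

By a piece we mean a nonempty intersection of a cell of $Z$ with a fibre of $z\mapsto\Lambda_z$. Write $\Lambda_\sigma$ for the lattice attached to a piece $\sigma$. By 2.1(2), each cell contains finitely many pieces, and each piece is defined in an apartment by finitely many affine inequalities, strict or not. The group $H$ permutes the pieces with finitely many orbits. The stabilizers $H_\sigma$ are compact and open.

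Let $\mathrm{eu}$ denote the Euler characteristic with compact supports. It is additive on semialgebraic subsets of a finite polyhedron. Put
$$\Phi_N=\sum_{\sigma\bmod H}\frac{\mathrm{eu}(\sigma)}{\mathrm{vol}(H_\sigma)}\,\mathbf 1_{\Lambda_\sigma}.$$

The set $\sigma\cap Z_R$ is semialgebraic, because $\sigma$ and $o$ lie in a common apartment. The set $C(w)\cap Z_R$ is compact and convex, so its Euler characteristic is $1$ unless it is empty. As $C(w)$ is a union of pieces, additivity gives
$$(1)\qquad \mathbf 1_{\Lambda(R)}=\sum_\sigma\mathrm{eu}(\sigma\cap Z_R)\,\mathbf 1_{\Lambda_\sigma}.$$
The coefficients in (1) are bounded independently of $\sigma$ and $R$. Indeed, $\mathbf 1_\sigma$ is an integral combination of characteristic functions of compact convex polytopes. Each polytope meets any closed ball in a set of Euler characteristic $0$ or $1$. The resulting bound depends only on the $H$-orbit of $\sigma$.

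Let $f\in\mathcal S(X)$. For $N$ large, it satisfies the hypothesis of Lemma 2.2. Then (1) gives
$$\ell(f)=\sum_\sigma\mathrm{eu}(\sigma\cap Z_R)\,\ell(Op(\mathbf 1_{\Lambda_\sigma})f).$$
The sum of the terms $\ell(Op(\mathbf 1_{\Lambda_{\sigma'}})f)$ over the orbit of $\sigma$ converges absolutely by 1.3(2). Its value is $\mathrm{vol}(H_\sigma)^{-1}I(\mathbf 1_{\Lambda_\sigma};\ell,f)$. Letting $R$ tend to infinity, dominated convergence gives $\ell(f)=I(\Phi_N;\ell,f)$. $\square$

## 3. Dilations of symbols

### 3.1 First estimates

In sections 3 and 4, $F=\mathbb R$. For a function $b$ on $W$ and $\lambda\geq1$, put $b^{[\lambda]}(w)=b(w/\lambda)$. A subset of $C_c^\infty(W)$ is called bounded if its elements are supported in one compact set and each derivative is uniformly bounded on it.

For a polynomial $P$ on $W$, the formula of 1.3 defines a differential operator $Op(P)$ with polynomial coefficients. If $a$ or $b$ is a polynomial, the Leibniz rule gives
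$$Op(a)Op(b)=Op\Big(\sum_\alpha\frac{(-i)^{|\alpha|}}{\alpha!}\,\partial_\xi^\alpha a\;\partial_x^\alpha b\Big).$$
Suppose that $P$ has degree at most $d$, and let $P_d$ be its homogeneous part of degree $d$. For $b\in C_c^\infty(W)$ we obtain
$$(1)\qquad \lambda^{-d}\,Op(b^{[\lambda]})\,Op(P)=Op\big((P_d\,b+\lambda^{-1}b_1)^{[\lambda]}\big).$$
Here $b_1$ is supported in the support of $b$. It stays in a bounded set when $b$ does, the coefficients of $P$ are bounded, and $\lambda\geq1$. The same holds for the product in the opposite order.

**Lemma.** *(i) Fix $s,t\in\mathbb N$. For $b$ in a bounded set and $\lambda\geq1$,*
$$\|g(\ell,b^{[\lambda]})\|_t\ll\lambda^{m+s+t}\,\|\ell\|_{-s}.$$

*(ii) For $b\in C_c^\infty(W)$ and $f\in\mathcal S(X)$, we have $Op(b^{[\lambda]})f\to b(0)f$ in $\mathcal S(X)$ as $\lambda\to\infty$.*

Proof. Let $P$ and $P'$ be polynomials of degrees at most $s$ and $t$. By (1),
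$$Op(P)Op(b^{[\lambda]})Op(P')=\lambda^{s+t}Op(b_2^{[\lambda]}),$$
with $b_2$ in a bounded set. The Hilbert–Schmidt norm of $Op(b_2^{[\lambda]})$ is a constant times $\lambda^m\|b_2\|_{L^2}$. Hence, for $u\in\mathcal S(X)$,
$$\langle Op(P')u,g(\ell,b^{[\lambda]})\rangle=\ell\big(Op(b^{[\lambda]})Op(P')u\big)\ll\lambda^{m+s+t}\|\ell\|_{-s}\|u\|_{L^2}.$$
This is (i).

For (ii), write $b(x,\xi)=\int\check b(x',\xi')e^{i\xi'(x)+i\xi(x')}dx'\,d\xi'$, with $\check b$ a Schwartz function. Then
$$Op(b^{[\lambda]})f(x)=\int\check b(x',\xi')\,e^{i\xi'(x)/\lambda}f(x+x'/\lambda)\,dx'\,d\xi' .$$
Dominated convergence applies in each norm $\|\cdot\|_s$. $\square$

### 3.2 Division

**Lemma.** *Fix $d\geq1$ and $c>0$. Let $b$ vary in a bounded subset of $C_c^\infty(W)$, and let $P$ vary among polynomials of degree at most $d$ with bounded coefficients. Suppose that $|P_d|\geq c$ on the support of $b$. Then, for $\lambda\geq1$,*
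$$Op(b^{[\lambda]})=\lambda^{-d}\big(Op(b'^{[\lambda]})\,Op(P)+Op(b''^{[\lambda]})\big),$$
*where $b'$ and $b''$ stay in a bounded subset of $C_c^\infty(W)$.*

Proof. Apply 3.1(1) to $b/P_d$. This gives
$$Op(b^{[\lambda]})=\lambda^{-d}Op((b/P_d)^{[\lambda]})Op(P)-\lambda^{-1}Op(b_1^{[\lambda]}).$$
The function $b_1$ satisfies the same hypotheses as $b$. After $d$ such steps, the remainder carries the factor $\lambda^{-d}$. $\square$

## 4. The limit in the real case

### 4.1 The gradient of the norm

Put $Z=H/K$, with base point $o$, and let $r=\dim Z$. Give $Z$ the invariant metric for which $Y\in\mathfrak p=T_oZ$ has squared length $|Y|^2=\mathrm{tr}(Y^2)$, the trace being taken on $X$. Then $Z$ is complete and simply connected, and its curvature is bounded and nonpositive. The theorem is insensitive to rescaling the Haar measure of $H$, so we assume that this measure projects to the Riemannian measure on $Z$.

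For $w\in W$, let $\zeta_w$ be the gradient of the function $ho\mapsto\frac12|h^{-1}w|^2$ on $Z$. We have
$$(1)\qquad\zeta_{hw}=h_*\zeta_w,\qquad\zeta_{tw}=t^2\zeta_w,\qquad(\zeta_w(o),Y)=-(Yw,w)\quad\text{for }Y\in\mathfrak p .$$

Choose real homogeneous generators $p_i$, of positive degrees, of the algebra of $H$-invariant polynomials on $W$. Let $p$ be the sum of even powers of the $p_i$, chosen to have one common degree $d>0$.

**Lemma.** *We have $|w|^2\ll|\zeta_w(o)|+p(w)^{2/d}$ on $W$.*

Proof. By homogeneity, it suffices to show that the right side vanishes only at $0$. Suppose $\zeta_w(o)=0$. Then $(Yw,w)=0$ for all $Y\in\mathfrak h$, because the Lie algebra of $K$ acts by skew-symmetric operators. So $w$ is a critical point of the Hermitian norm on its orbit in $W\otimes\mathbb C$ under the complexification of $H$. By the theorem of Kempf and Ness ([KN]), this orbit is closed. If also $p(w)=0$, all invariants of positive degree vanish at $w$. The closure of the orbit then contains $0$, so $w=0$. $\square$

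### 4.2 The truncation functions

Orient $Z$, and let $\mathrm{vol}$ be its volume form. Write $h^*\mathrm{vol}=\varepsilon(h)\mathrm{vol}$, with $\varepsilon(h)=\pm1$. There is a closed $r$-form $U$ on $TZ$ with the following properties:

- it is supported in the closed unit disc bundle;
- it has integral $1$ on each fibre;
- it satisfies $h^*U=\varepsilon(h)U$.

Indeed, the Gaussian Thom form of [MQ] is canonically attached to the metric, the connection and the orientation. Pull it back by $v\mapsto v/\sqrt{1-|v|^2}$ and extend by zero. If $r=0$, then $U=1$.

Define a smooth function $\tau$ on $W$ by $(\zeta_w^*U)_o=\tau(w)\,\mathrm{vol}_o$. By 4.1(1),
$$(1)\qquad(\zeta_w^*U)_{ho}=\tau(h^{-1}w)\,\mathrm{vol}_{ho}.$$
Fix $\kappa\in C_c^\infty(\mathbb R)$, nonnegative and equal to $1$ on $[-1,1]$. Put
$$\beta=\kappa\circ p,\qquad\phi=\beta\tau,\qquad\Phi_N=\phi^{[2^N]}.$$
The function $\beta$ is $H$-invariant. By Lemma 4.1, $\phi$ has compact support.

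We shall deform this truncation. Let $\nu$ be the gradient of the function $\varrho(z)=\sqrt{1+\mathrm{dist}(o,z)^2}$. We have $|\nu|\le1$. The covariant derivative of $\nu$ is bounded, by Hessian comparison. Put $T=[1/4,1]\times[0,3]$. For $w\in W$, define
$$\sigma_w:Z\times T\to TZ,\quad\sigma_w(z,t,u)=t\zeta_w(z)+u\nu(z),\qquad\Omega_w=\beta(w)\,\sigma_w^*U .$$
Thus $\Omega_w$ is a closed $r$-form on $Z\times T$. By a coefficient of $\Omega$ at a point, we mean the function of $w$ obtained by evaluating $\Omega_w$ on $r$ unit tangent vectors at that point.

**Lemma.** *Every coefficient of $\Omega$ at $(ho,t,u)$ has the form $hb$, where $b$ lies in a fixed bounded subset of $C_c^\infty(W)$. On the support of $b$,*
$$|t\zeta_w(o)+u\,(h^{-1}_*\nu)(o)|\le1.$$

Proof. Translate by $h^{-1}$. Then $b(w)$ is $\pm\beta(w)$ times the value, on unit vectors at $(o,t,u)$, of the pull-back of $U$ by $t\zeta_w+u\,h_*^{-1}\nu$. This is a smooth function of $w$, of $(t,u)$, of the vectors, and of the $1$-jet of $h_*^{-1}\nu$ at $o$. All these parameters except $w$ stay in a compact set.

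The stated inequality follows from the support of $U$. It implies $|\zeta_w(o)|\le16$. Also $p$ is bounded on the support of $\beta$. By Lemma 4.1, the supports lie in one compact set. $\square$

### 4.3 Changing the truncation

From here to 4.5, fix $f\in\mathcal S(X)$, $\ell\in\mathcal I(X)$, and $s$ with $\|\ell\|_{-s}<\infty$. Implied constants may depend on these data.

Apply the distribution $b\mapsto\ell(Op(b^{[\lambda]})f)$ to $\Omega$ in the variable $w$. The result is a smooth closed $r$-form $\Theta_\lambda$ on $Z\times T$. By 1.3(1) and Lemmas 1.2, 3.1(i) and 4.2, its norm satisfies
$$(1)\qquad|\Theta_\lambda(ho,t,u)|\ll\lambda^{m+s+s_0}\,\Xi(h).$$
So the integral
$$J_\lambda(t,u)=\int_{Z\times\{(t,u)\}}\Theta_\lambda$$
converges absolutely. By 4.2(1) and the equality $\zeta_{w/2}=\zeta_w/4$,
$$(2)\qquad J_\lambda(1,0)=I(\phi^{[\lambda]};\ell,f),\qquad J_\lambda(1/4,0)=I((\beta\,\tau^{[2]})^{[\lambda]};\ell,f).$$

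**Lemma.** *The number $J_\lambda(t,u)$ does not depend on $(t,u)\in T$.*

Proof. Let $T'$ be a segment in $T$. For $j\geq1$, apply Stokes' formula on $Z\times T'$ to the compactly supported form $\kappa(\varrho/j)\,\Theta_\lambda$. The difference of its integrals at the two ends of $T'$ is, up to sign,
$$\int_{Z\times T'}d(\kappa(\varrho/j))\wedge\Theta_\lambda .$$
The first factor has norm $\ll1/j$, and the second is integrable by (1). Let $j$ tend to infinity. $\square$

### 4.4 Distant points

At $(t,u)=(1,3)$, the truncation attached to a distant point of $Z$ lives in a region of $W$ where $f$ is negligible.

**Lemma.** *Let $k\geq1$. For $\lambda\geq1$ and $\mathrm{dist}(o,z)\geq1$,*
$$|\Theta_\lambda(z,1,3)|\ll\lambda^{m+s-2k}.$$

Proof. Write $z=ho$, with $h=e^Y$, $Y\in\mathfrak p$ and $|Y|\geq1$. Then $(h_*^{-1}\nu)(o)=Y/\sqrt{1+|Y|^2}$. Let $hb$ be a coefficient of $\Omega$ at $(z,1,3)$. Take the component along $Y/|Y|$ in the inequality of Lemma 4.2, and use 4.1(1). On the support of $b$, we get
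$$(1)\qquad\frac{(Yw,w)}{|Y|}\geq\frac{3|Y|}{\sqrt{1+|Y|^2}}-1\geq1 .$$

Let $(l_j)$ be the coordinates in an orthonormal basis of $W$ that diagonalizes $Y$, and let $\mu_j$ be the eigenvalues. We have $|\mu_j|\le|Y|$. So (1) implies $\sum_{\mu_j>0}l_j(w)^2\geq1$ on the support of $b$. Put
$$\Delta=\sum_{\mu_j>0}Op(l_j)^2 .$$
Lemma 3.2 applies to $b$ and the operator $\Delta^k$, uniformly in $Y$. With 1.3(1) and Lemma 3.1(i), it gives
$$\ell\big(Op((hb)^{[\lambda]})f\big)\ll\lambda^{m+s-2k}\big(\|\Delta^kh^{-1}f\|_{L^2}+\|h^{-1}f\|_{L^2}\big).$$

The operator $h$ is unitary on $L^2(X)$, and
$$h\Delta h^{-1}=\sum_{\mu_j>0}e^{-2\mu_j}Op(l_j)^2 .$$
The coefficients of this operator are bounded independently of $Y$. Hence $\|\Delta^kh^{-1}f\|_{L^2}=\|(h\Delta h^{-1})^kf\|_{L^2}\ll\|f\|_{2k}$. $\square$

### 4.5 Proof of Theorem 1.4(i) for $F=\mathbb R$

By 4.3, we have $I(\phi^{[\lambda]};\ell,f)=J_\lambda(1,3)$. Let $Z_1$ be the closed ball of radius $1$ about $o$. We split the integral $J_\lambda(1,3)$ into its parts outside and inside $Z_1$.

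Outside $Z_1$, combine Lemma 4.4, raised to the power $\epsilon$, with 4.3(1), raised to the power $1-\epsilon$. The integrand is then
$$\ll\lambda^{m+s+s_0-2k\epsilon}\,\Xi^{1-\epsilon}.$$
Take $k$ large. By Lemma 1.2(ii), this part tends to $0$ as $\lambda\to\infty$.

The part inside $Z_1$ equals $\ell(Op(b^{[\lambda]})f)$, where
$$b(w)=\beta(w)\int_{Z_1}(\zeta_w+3\nu)^*U .$$
The function $b$ belongs to $C_c^\infty(W)$ and does not depend on $\lambda$. By Lemma 3.1(ii), this part tends to $b(0)\ell(f)$.

It remains to compute $b(0)=\int_{Z_1}(3\nu)^*U$. On the boundary of $Z_1$ we have $|3\nu|>1$. So this integral is the sum of the indices of the zeros of $\nu$ in $Z_1$. The only zero is $o$, where the derivative of $\nu$ is the identity. Hence $b(0)=1$. $\square$

### 4.6 Proof of Theorem 1.4(ii)

In this paragraph the implied constants do not depend on $f$ or $\ell$. Put $D=Op(p)$. It commutes with $H$ because $p$ is invariant.

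We have $\phi^{[2\lambda]}=(\beta^{[2]}\tau^{[2]})^{[\lambda]}$. By Lemma 4.3 and 4.3(2),
$$(1)\qquad I(\phi^{[2\lambda]};\ell,f)-I(\phi^{[\lambda]};\ell,f)=I(b^{[\lambda]};\ell,f),\qquad\text{where } b=(\beta^{[2]}-\beta)\,\tau^{[2]} .$$
The function $b$ has compact support by Lemma 4.1. We have $p\geq1$ on this support.

Apply Lemma 3.2 to $b$ and the operator $D^k$, whose symbol has leading part $p^k$. Since $D$ commutes with $H$, we obtain
$$I(b^{[\lambda]};\ell,f)=\lambda^{-kd}\big(I(b'^{[\lambda]};\ell,D^kf)+I(b''^{[\lambda]};\ell,f)\big),$$
with $b'$ and $b''$ in a bounded set. By 1.3(2), 1.2(2) and Lemma 3.1(i), this gives
$$(2)\qquad I(b^{[\lambda]};\ell,f)\ll\lambda^{m+s+s_0-kd}\,\|\ell\|_{-s}\big(\|D^kf\|_B+\|f\|_B\big).$$
In the same way, $I(\phi;\ell,f)\ll\|\ell\|_{-s}\|f\|_B$.

By part (i) of the theorem and (1),
$$\ell(f)=I(\phi;\ell,f)+\sum_{N\geq0}I(b^{[2^N]};\ell,f).$$
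Choose $k$ with $kd>m+s+s_0$, and sum the bounds (2). $\square$

### 4.7 Compact supports

We regard $X$ as a subspace of $W$.

**Lemma.** *Let $f\in\mathcal S(X)$, and suppose that $p$ is bounded on the support of $f$. There is $f^c\in C_c^\infty(X)$ with the same image as $f$ in $\overline{\mathcal S}(X)$, supported in the closure of $H\cdot\mathrm{Supp}(f)$.*

Proof. Put $\|h\|=\mathrm{tr}(h\,{}^th)$. By Lemma 4.1, there are $R,c>0$ with the following property. If $x\in\mathrm{Supp}(f)$ and $|h^{-1}x|\geq R$, then $|\zeta_x(ho)|\geq c|h^{-1}x|^2$.

Start from $o$ and follow the field $-\zeta_x/|\zeta_x|$ as long as $|h^{-1}x|>R$. The function $\log|h^{-1}x|$ decreases at speed at least $c$. So there is a constant $a_0$ such that

(1) for each $x\in\mathrm{Supp}(f)$, some $h\in H$ satisfies $|h^{-1}x|\le R$ and $\|h\|\le(2+|x|^2)^{a_0}$.

Choose $\theta\in C_c^\infty(X)$, nonnegative and equal to $1$ on the ball of radius $2R$. For $a$ large, put
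$$v(h,x)=\theta(h^{-1}x)\,\kappa\big(\|h\|(2+|x|^2)^{-a}\big),\qquad v(x)=\int_Hv(h,x)\,dh .$$
If $h$ is as in (1), then $v(hh_1,x)=1$ for $h_1$ in a fixed neighbourhood of $1$. So $v(x)$ is bounded below on $\mathrm{Supp}(f)$.

On the support of $v(h,x)$, the norm $\|h\|$ is bounded by a polynomial in $|x|$. Hence all derivatives in $x$ of $v(h,x)$ and of $v(x)$ have polynomial growth in $x$, uniformly in $h$. Put $f_h(x)=f(x)v(h,x)/v(x)$. Every Schwartz seminorm of $f_h$ decreases faster than any power of $\|h\|$, and $f=\int_Hf_h\,dh$. Therefore
$$f^c=\int_H\chi(h)\,h^{-1}f_h\,dh$$
converges in $\mathcal S(X)$. It is supported in $\mathrm{Supp}(\theta)$ and in the closure of $H\cdot\mathrm{Supp}(f)$. It satisfies $\ell(f^c)=\ell(f)$ for every $\ell\in\mathcal I(X)$. $\square$

## 5. The transfer conjecture and the density principle

### 5.1 Orbital integrals on the Lie algebras

We return to the notation of the introduction. Put $X_0=\mathfrak{gl}_{n+1}(F)$. For $V\in\mathcal V$, let $X_V\subset\mathfrak{gl}_{n+1}(E)$ be the space of matrices that are self-adjoint for the extended form $V$. The symbol $\bullet$ stands for $0$ or for an element of $\mathcal V$. The group $H_\bullet$ acts on $X_\bullet$ by conjugation. We take $\chi=\eta\circ\det$ on $H_0$, and $\chi=1$ on $H_V$.

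The block decomposition of matrices writes $X_\bullet$ as the sum of the adjoint representation, a trivial line, and a faithful self-dual representation. So the hypotheses of 1.1 hold, including (H).

Define $\pi:X_\bullet\to Q=F^{2n+1}$ by the coefficients of the characteristic polynomial and the numbers $e^*x^ie$, $1\le i\le n$. We use the following standard facts ([RS], [JR], [Z2]).

(1) The components of $\pi$ generate the algebra of $GL_n$-invariant polynomials. The regular semisimple elements form the inverse image of a Zariski open set $Q_{rs}$. Over the algebraic closure, $\pi$ is a principal $GL_n$-bundle above $Q_{rs}$.

(2) Let $a\in Q_{rs}$. Its fibre in $X_0$ is a single $H_0$-orbit. Its fibre in $X_V$ is nonempty for exactly one $V$, and is then a single $H_V$-orbit. Two regular semisimple elements have the same image under $\pi$ if and only if they are conjugate under $GL_n(E)$.

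For regular semisimple $x\in X_0$, put $\omega(x)=\eta(\det(e^*,e^*x,\dots,e^*x^n))$. On $X_V$, put $\omega=1$. For $f\in\mathcal S(X_\bullet)$ and $a\in Q_{rs}$, define
$$O(a,f)=\omega(x)f^{H_\bullet}(x)\quad\text{if }a=\pi(x)\text{ with }x\in X_\bullet,$$
and put $O(a,f)=0$ if there is no such $x$. By (1), the size of $h$ is bounded by a polynomial in that of $h^{-1}xh$, locally uniformly in the regular semisimple element $x$. So $O(a,\cdot)$ belongs to $\mathcal I(X_\bullet)$, and $O(a,f)$ is continuous in $a$.

We say that $f\in\mathcal S(X_0)$ and $(f_V)\in\prod_V\mathcal S(X_V)$ match if $O(a,f)=\sum_VO(a,f_V)$ for all $a\in Q_{rs}$.

Almost every element of $X_\bullet$ is regular semisimple. Corollary 1.4 therefore gives the density principle for Lie algebras.

**Proposition.** *If $f\in\mathcal S(X_\bullet)$ and $O(a,f)=0$ for all $a\in Q_{rs}$, then $\ell(f)=0$ for all $\ell\in\mathcal I(X_\bullet)$.*

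### 5.2 Invariant differential operators

In this paragraph and the next, $F=\mathbb R$. Each pair $(H_\bullet,X_\bullet)$ is a real form of $(GL_n(\mathbb C),\mathfrak{gl}_{n+1}(\mathbb C))$. Let $\mathcal A$ be the algebra of $GL_n(\mathbb C)$-invariant algebraic differential operators on $\mathfrak{gl}_{n+1}(\mathbb C)$. The group $H_\bullet$ is Zariski dense in $GL_n(\mathbb C)$. So, for every $\bullet$, we can identify $\mathcal A$ with the algebra of $H_\bullet$-invariant differential operators on $X_\bullet$ with polynomial coefficients.

The existence of matching functions does not depend on the Haar measures, and we choose them as follows. Fix translation-invariant algebraic volume forms on $\mathfrak{gl}_{n+1}(\mathbb C)$ and on $GL_n(\mathbb C)$. By 5.1(1), their quotient is an algebraic volume form on the complexification of $Q_{rs}$. On all the real forms, use the absolute values of these three forms. Integration along the fibres of $\pi$ gives, with one measure $da$ for all $\bullet$,
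$$(1)\qquad\int_{X_\bullet}(\varphi\circ\pi)\,\omega f\,dx=\int_{Q_{rs}}\varphi(a)\,O(a,f)\,da\qquad\text{for }\varphi\in C_c^\infty(Q_{rs}),$$
$$(2)\qquad\|f\|_B^2=\int_{Q_{rs}}|O(a,f)|^2\,da .$$

**Lemma.** *Suppose that $f$ and $(f_V)$ match, and let $D\in\mathcal A$. Then $Df$ and $(Df_V)$ match, and*
$$\|Df\|_B^2=\sum_V\|Df_V\|_B^2 .$$

Proof. The transpose ${}^tD$ belongs to $\mathcal A$. The chain rule gives
$${}^tD(\varphi\circ\pi)=\sum_\alpha c_\alpha\cdot(\partial^\alpha\varphi)\circ\pi .$$
The $c_\alpha$ are polynomials on $\mathfrak{gl}_{n+1}(\mathbb C)$ that do not depend on the real form. Taking monomials for $\varphi$ shows, by induction on $|\alpha|$, that they are invariant. So they are polynomials in $\pi$. There is thus a differential operator $D^\flat$ on $Q$, independent of $\bullet$, such that ${}^tD(\varphi\circ\pi)=(D^\flat\varphi)\circ\pi$.

Let $\varphi\in C_c^\infty(Q_{rs})$. The function $\omega$ is locally constant near the support of $\varphi\circ\pi$. So $(\varphi\circ\pi)\,\omega$ is smooth on $X_\bullet$, and its derivatives have polynomial growth. Integrating by parts in (1), we obtain, for $u\in\mathcal S(X_\bullet)$,
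$$\int\varphi(a)\,O(a,Du)\,da=\int(D^\flat\varphi)(a)\,O(a,u)\,da .$$
This proves the first assertion. The second follows from (2), since for each $a$ at most one of the terms $O(a,Df_V)$ is nonzero. $\square$

### 5.3 Transfer for the Lie algebras

We need the theorem of Xue ([X]), in its Lie algebra form:

(1) the elements of $\mathcal S(X_0)$ that admit a match are dense in $\mathcal S(X_0)$, and the elements of $\prod_V\mathcal S(X_V)$ that admit a match are dense in $\prod_V\mathcal S(X_V)$.

The usual variants of the definitions do not affect this statement. They rescale the matrices, change the transfer factor by a constant depending on $V$, or omit the trivial line. That line is restored by taking tensor products with $\mathcal S(\mathbb R)$.

**Theorem.** *Every element of $\mathcal S(X_0)$ matches an element of $\prod_V\mathcal S(X_V)$, and conversely. The same holds for compactly supported smooth functions.*

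Proof. Let $f\in\mathcal S(X_0)$. By (1), choose a sequence $f_j\to f$ such that each $f_j$ matches a family $(f_{j,V})$. Fix $V$, and let $D\in\mathcal A$ be the operator that Theorem 1.4(ii) gives for $X_V$. By Lemma 5.2, for every $k\geq0$,
$$\|D^k(f_{i,V}-f_{j,V})\|_B\le\|D^k(f_i-f_j)\|_B .$$
By 1.2(2), the right side tends to $0$ as $i,j\to\infty$. By Theorem 1.4(ii) and 1.1(1), the sequence $(f_{j,V})_j$ is a Cauchy sequence in the Fréchet space $\overline{\mathcal S}(X_V)$. Let $f_V\in\mathcal S(X_V)$ represent its limit. Each form $O(a,\cdot)$ is continuous on $\overline{\mathcal S}(X_V)$. So $f$ and $(f_V)$ match.

For the converse, exchange the two sides. Use the operator $D$ attached to $X_0$ and the equality in Lemma 5.2.

Finally, suppose that the given functions have compact support. Choose $\varphi\in C_c^\infty(Q)$ equal to $1$ on the image of their supports. Multiply a Schwartz match by $\varphi\circ\pi$. The product is still a match. The invariant polynomial $p$ is bounded on its support, by 5.1(1). Lemma 4.7 replaces it by compactly supported functions with the same orbital integrals. $\square$

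### 5.4 Removing a hypersurface

The field $F$ is again arbitrary. Fix $\delta\in E^\times$ with $\bar\delta=-\delta$. Put $\Pi(x)=\det(x^2-\delta^2)$. This is a polynomial in $\pi(x)$, the same for all $\bullet$. Let $X_\bullet^\circ$ be the open set where $\Pi\neq0$.

For $F=\mathbb R$, we use the Schwartz spaces of Nash manifolds defined in [AG]. The Schwartz space of a semialgebraic open subset is the closed subspace of functions that vanish, with all their derivatives, on its complement. Multiplication by $\Pi^{-1}$ preserves $\mathcal S(X_\bullet^\circ)$.

**Lemma.** *Proposition 5.1 remains true with $X_\bullet^\circ$ in place of $X_\bullet$. So does Theorem 5.3 when $F=\mathbb R$.*

Proof. Let $F$ be non-archimedean. Let $\ell$ be an equivariant distribution on $X_\bullet^\circ$, and let $f\in\mathcal S(X^\circ_\bullet)$ have vanishing orbital integrals. Choose a compact open set $C\subset F^\times$ containing $\Pi(\mathrm{Supp} f)$. Then $\mathbf 1_C(\Pi)\ell$ belongs to $\mathcal I(X_\bullet)$, and Proposition 5.1 gives $\ell(f)=0$.

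Let $F=\mathbb R$. Choose a smooth dyadic partition of unity $1=\sum_{j\geq0}\kappa_j$ on $\mathbb R^\times$. Here $\kappa_0$ is supported in $|t|\geq1/2$, and for $j\geq1$ the function $\kappa_j$ is supported in $2^{-j-1}\le|t|\le2^{-j+1}$. The $k$-th derivative of $\kappa_j$ is $\ll2^{jk}$. Put $\tilde\kappa_j=\kappa_{j-1}+\kappa_j+\kappa_{j+1}$, with $\kappa_{-1}=0$. For $f\in\mathcal S(X_\bullet^\circ)$, put $f_j=\kappa_j(\Pi)f$. Since $\Pi^{-k}f$ is a Schwartz function for every $k$, we have

(1) $2^{jk}f_j\to0$ in $\mathcal S(X_\bullet)$ for every $k$, and $f=\sum_jf_j$.

If $\ell$ is an equivariant distribution on $X^\circ_\bullet$, then each $\kappa_j(\Pi)\ell$ belongs to $\mathcal I(X_\bullet)$. So (1) and Proposition 5.1 give the density statement.

Now let $f\in\mathcal S(X_0^\circ)$. By (1) and a diagonal argument, there are integers $k_j\to\infty$ such that $2^{jk_j}f_j\to0$. The matching pairs form a closed subspace of $\mathcal S(X_0)\times\prod_V\mathcal S(X_V)$. By Theorem 5.3, this subspace surjects onto $\mathcal S(X_0)$. By the open mapping theorem, sequences tending to $0$ lift to sequences tending to $0$. So there are matches $(f_{j,V})$ of $f_j$ such that $2^{jk_j}f_{j,V}\to0$. The series
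$$f_V=\sum_j\tilde\kappa_j(\Pi)f_{j,V}$$
then converges in $\mathcal S(X_V^\circ)$. The family $(f_V)$ matches $\sum_j\tilde\kappa_j(\Pi)f_j=f$. The converse is proved in the same way.

For compact supports, choose the function $\varphi$ in the proof of Theorem 5.3 with support in $\Pi\neq0$. The support condition in Lemma 4.7 keeps the result inside $X^\circ_\bullet$. $\square$

### 5.5 Proof of the first theorem of the introduction

Write $G_0=S$. For $t\in E^\times$ of norm $1$, let $G_{\bullet,t}$ be the open set of $\gamma\in G_\bullet$ with $\det(\gamma-t)\neq0$. The Cayley transform
$$c_t(x)=t(x+\delta)(x-\delta)^{-1}$$
is an $H_\bullet$-equivariant algebraic isomorphism from $X_\bullet^\circ$ onto $G_{\bullet,t}$. Its inverse is $\gamma\mapsto\delta(\gamma+t)(\gamma-t)^{-1}$. It commutes with conjugation by $GL_n(E)$, and $x$ and $c_t(x)$ generate the same algebra. So it preserves regular semisimplicity and the correspondence of orbits.

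We compare the transfer factors. We have
$$c_t(x)^i=t^i(x+\delta)^i(x-\delta)^{n-i}(x-\delta)^{-n}.$$
The polynomials $t^i(y+\delta)^i(y-\delta)^{n-i}$, $0\le i\le n$, form a basis of the polynomials in $y$ of degree at most $n$. Hence, with $k=\lfloor(n+1)/2\rfloor$,
$$(1)\qquad\omega_S(c_t(x))=C_t\,\tilde\eta(\det(x-\delta))^{k-n}\,\tilde\eta(\det(x+\delta))^{-k}\,\omega(x),$$
for a constant $C_t\neq0$. The factor in front of $\omega(x)$ is $H_0$-invariant. Multiplication by it is an automorphism of $\mathcal S(X_0^\circ)$ and of $C_c^\infty(X_0^\circ)$.

By Lemma 5.4 and (1), both assertions of the theorem hold for Schwartz functions on the sets $G_{\bullet,t}$, for each fixed $t$. The transfer also holds for compactly supported functions on these sets. Such functions extend by zero to $G_\bullet$. At the elements having $t$ as an eigenvalue, their orbital integrals vanish on both sides.

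It remains to decompose an arbitrary function. Choose distinct elements $t_1,\dots,t_{n+2}$ of norm $1$, and put $d_i(\gamma)=|\det(\gamma-t_i)|_E$, where $|z|_{\mathbb C}=z\bar z$. The characteristic polynomial is monic of degree $n+1$. So $\max_id_i$ is bounded below by a positive constant.

For non-archimedean $F$, let $\theta_i$ be the characteristic function of the set where $i$ is the first index at which this maximum is attained. It is locally constant.

For $F=\mathbb R$, choose a smooth function $v\geq0$ on $[0,1]$ that vanishes near $0$ and is positive on $[1/(n+2),1]$. Put
$$v_i=v\Big(d_i\Big/\sum_jd_j\Big),\qquad\theta_i=v_i\Big/\sum_jv_j .$$
The derivatives of $\theta_i$ have polynomial growth.

In both cases the $\theta_i$ are $H_\bullet$-invariant, their sum is $1$, and $\theta_i$ vanishes near the complement of $G_{\bullet,t_i}$. Every $f\in\mathcal S(G_\bullet)$ is the sum of the functions $\theta_if\in\mathcal S(G_{\bullet,t_i})$. These have compact support if $f$ does, and their regular semisimple orbital integrals vanish if those of $f$ do. The theorem follows by linearity. $\square$

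Combine this theorem with Zhang's transfer theorem for non-archimedean fields ([Z2]). We obtain a statement valid for every $F$.

**Corollary.** *Matching induces an isomorphism $\overline{\mathcal S}(S)\simeq\bigoplus_V\overline{\mathcal S}(G_V)$, which is topological if $F=\mathbb R$. Dually, every $(H_0,\eta\circ\det)$-equivariant distribution on $S$ corresponds to a unique family of $H_V$-invariant distributions on the groups $G_V$, and conversely.*

Proof. By the transfer, the matching relation projects onto both spaces. By the density principle, it is the graph of a bijection. For $F=\mathbb R$ this graph is closed, and the closed graph theorem applies. $\square$
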